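\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A Penrose inequality for the Schwarzian derivative]{A Penrose inequality for the Schwarzian derivative in quasi-Fuchsian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find a quantity that is monotone along energy minimizing constant mean curvature surfaces in every quasi-Fuchsian manifold. It connects the area of a minimal surface to the $L^2$ norm of the Schwarzian derivative at infinity. We obtain a chain of inequalities between the Schwarzian, the least area, the renormalized volume and the Weil--Petersson distance, each of them sharp at the Fuchsian locus.
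As an application, we show that on a Bers slice the Schwarzian satisfies in quadratic mean the bound that is, pointwise, Nehari's \emph{sufficient} condition for univalence. We also show that the mapping torus of a pseudo-Anosov map with dilatation $\lambda$ has volume at most $\pi|\chi|\log\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

Each end of a quasi-Fuchsian manifold $M\cong S\times\R$ has a projective structure at infinity, whose Schwarzian derivative is a holomorphic quadratic differential $\phi$.
Using the surfaces of Epstein \cite{epstein1984}, Quinn showed in \cite{quinn2020} that $\phi$ governs the first order behavior of the constant mean curvature surfaces that foliate a neighborhood of infinity \cite{mazzeo-pacard2011}.
That result is asymptotic. Here we follow constant mean curvature surfaces all the way from infinity to a minimal surface, and we find that they constrain $\phi$ globally.

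Let $S$ be closed of genus at least two, and write
\[
c=2\pi|\chi(S)|
\]
for its hyperbolic area. Let $\|\phi\|$ be the $L^2$ norm of $\phi$ in the hyperbolic metric at infinity, and let $A$ be the least area of a closed surface that separates the two ends of $M$. Our main result is an inequality of Penrose type, in which $-\|\phi\|^2$ plays the part of the mass.

\begin{thm}
\label{main-intro}
In every quasi-Fuchsian manifold $c/2\le A\le c$, and the quadratic differential at infinity of either end satisfies
\[
\|\phi\|^2\le A\Big(1-\frac{A}{c}\Big).
\]
Equality holds if and only if the manifold is Fuchsian.
\end{thm}

The same argument compares $A$ with the renormalized volume $V_R$, and then $V_R$ with the Weil--Petersson distance. Normalizations are fixed in Sections \ref{prelim-section} and \ref{epstein-section}.

\begin{thm}
\label{volume-intro}
If $M$ has surfaces at infinity $X$ and $Y$, then
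\[
\sech\Big(\frac{d_\WP(X,Y)}{\sqrt c}\Big)\le \exp\Big(-\frac{2V_R(M)}{c}\Big)\le\frac{2A}{c}-1 .
\]
\end{thm}

The two theorems imply a chain of inequalities whose constants do not depend on the genus:
\begin{equation}
\label{chain}
\|\phi\|^2\ \le\ c-A\ \le\ V_R(M)\ \le\ \tfrac14\,d_\WP(X,Y)^2 .
\end{equation}
The ratio of the two outer terms tends to $1$ as $Y\to X$, so each step is sharp.

The first application concerns the Bers embedding. Let $|\phi|_h$ denote the pointwise hyperbolic norm. Univalence forces $|\phi|_h\le 3/2$ by the theorem of Kraus and Nehari, and it follows from $|\phi|_h\le 1/2$ by another theorem of Nehari \cite{nehari1949}. For general univalent functions both constants are optimal. In quadratic mean, the smaller one is also necessary on a Bers slice.

\begin{thm}
\label{bers-intro}
Let $X$ be a hyperbolic surface or orbifold of finite area. Every $\phi$ in the closure of the Bers slice of $X$ satisfies
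\[
\frac{1}{\Area(X)}\int_X|\phi|_h^2\,dA_h\le\frac14 .
\]
If $X$ is a closed surface of injectivity radius at least $r$, then the supremum of the left side over the Bers slice is at least $\frac{\pi}{16}\big(1-\sech^6(r/2)\big)$.
\end{thm}

So, at large injectivity radius, the $L^2$ radius of a Bers slice is determined up to a factor of about $\sqrt\pi/2=0.886\ldots$. We do not determine the optimal constant.

The Kraus--Nehari bound is the source of the constant in Schlenker's inequality $V_R\le\frac32\sqrt c\,d_\WP$ \cite{schlenker2013}, and in the volume bounds for fibered manifolds of Kojima--McShane \cite{kojima-mcshane2018} and Brock--Bromberg \cite{brock-bromberg2016}. Our second application divides the right sides of those bounds by three.

\begin{thm}
\label{torus-intro}
Let $\psi$ be a pseudo-Anosov map of an oriented surface $S$ of finite type, with dilatation $\lambda$, Weil--Petersson translation length $\|\psi\|_\WP$ and mapping torus $M_\psi$. Then
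\[
\Vol(M_\psi)\le\sqrt{\tfrac{\pi}{2}|\chi(S)|}\;\|\psi\|_\WP\le\pi|\chi(S)|\log\lambda .
\]
\end{thm}

The figure-eight knot complement shows that the last $\pi$ cannot be replaced by $2.1$.

A foliation of $M$ by constant mean curvature surfaces need not exist \cite{huang-wang2013}. Thurston conjectured that one exists when $M$ is almost-Fuchsian; see \cite{cms2022,hlz2023} for partial results. We neither use nor prove this conjecture. We work with minimizers of $\Area-2H\Vol$, which may jump and may change their topology as $H$ varies. If $a(H)$ is the area of a minimizer, the monotone quantity is
\[
m(H)=a(H)\Big(1-\frac{(1-H^2)\,a(H)}{c}\Big).
\]
It is nonincreasing on $[0,1)$, it starts at $A(1-A/c)$, and it tends to $\|\phi\|^2$.

The idea of proving a Penrose inequality with isoperimetric surfaces is due to Bray \cite{bray1997}. The closest work to ours is that of Vargas Pallete and Viana \cite{vpv2021}. They prove monotonicity of the Hawking mass along isoperimetric surfaces in convex co-compact manifolds, and they recover $V_R$ from the isoperimetric profile. In our notation the Hawking mass is a multiple of $-m/\sqrt a$, which tends to zero at infinity and so loses $\phi$. The stronger monotonicity comes from keeping the traceless second fundamental form in the second variation, where the Gauss--Bonnet theorem evaluates it exactly. At $H=0$ this computation is Uhlenbeck's lower bound for the area of a stable minimal surface (see \cite{hass1995}). A different bound for $\|\phi\|$, by the length of the bending lamination, is due to Bridgeman, Brock and Bromberg \cite{bbb2019}, where it is also shown that $V_R\ge0$.

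%***********************************************
\section{Preliminaries}
\label{prelim-section}
%***********************************************

\subsection{Quasi-Fuchsian Manifolds}

Let $M=\H^3/\Gamma$ be quasi-Fuchsian, with domains of discontinuity $\Omega_\pm$. We write $X=\Omega_+/\Gamma$ and $Y=\Omega_-/\Gamma$, and $M=Q(X,Y)$. The orientation of $Y$ is reversed, so that $Q(X,X)$ is Fuchsian. The component of the complement of the convex core that faces $Y$ lifts to the union of the open half-spaces over round disks with closure in $\Omega_-$.

A \emph{region} is a set $U\subset M$ of finite perimeter that contains a neighborhood of the end $Y$ and misses a neighborhood of the end $X$. Thus $A$ is the infimum of $\Area(\partial U)$ over all regions. Two regions differ by a bounded set, and we put
\[
\Vol(U;U_0)=\Vol(U\setminus U_0)-\Vol(U_0\setminus U).
\]
Mean curvature is the average of the principal curvatures. It is computed with the outward normal and is positive for balls. This sign is opposite to that of \cite{quinn2020}.

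\subsection{The Schwarzian Derivative and Teichm\"uller Space}

Let $h$ be the conformal metric of curvature $-1$ on $X$. The Schwarzian derivative of a Riemann map of $\Omega_+$ descends to a holomorphic quadratic differential $\phi=\phi(X,Y)$ on $X$. For any quadratic differential $q$ we write
\[
|q|_h=\frac{|q|}{h},\qquad \|q\|^2=\int_X|q|_h^2\,dA_h,\qquad \|q\|_1=\int_X|q|_h\,dA_h .
\]
The Weil--Petersson and Teichm\"uller norms of a Beltrami differential $\mu$ are the suprema of $|\int\mu q|/\|q\|$ and $|\int\mu q|/\|q\|_1$ over holomorphic $q$. The first is also the least $L^2$ norm of a Beltrami differential that represents the same tangent vector. With these conventions a pseudo-Anosov map has Teichm\"uller translation length $\log\lambda$. The Cauchy--Schwarz inequality gives Linch's bound \cite{linch1974}
\begin{equation}
\label{linch}
d_\WP\le\sqrt{\Area(X)}\;d_T .
\end{equation}

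The \emph{Bers slice} of $X$ is the image of $Y\mapsto\phi(X,Y)$. This map is holomorphic on the Teichm\"uller space of the oppositely oriented surface, and it vanishes at $Y=X$. By the Ahlfors--Weill formula (see \cite{lehto1987}), its derivative there satisfies
\begin{equation}
\label{ahlfors-weill}
\|d\phi(\mu)\|=\tfrac12\|\mu\|_\WP .
\end{equation}

%***********************************************
\section{Epstein Surfaces}
\label{epstein-section}
%***********************************************

\subsection{The Poincar\'e Family}

Let $\Sigma_r$ be the Epstein surface of the metric $e^{2r}h$ on $X$. For large $r$ these surfaces are embedded and parallel, and they foliate a neighborhood of the end $X$ (see \cite[Sections 3 and 4]{quinn2020}). We regard $r$ as a function on this neighborhood, where $|\nabla r|=1$. Let $P_r$ be the region bounded by $\Sigma_r$. Let $H_*(x)$ be the mean curvature of the leaf through $x$, so that $\mathrm{div}\,\nabla r=2H_*$.

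\begin{lem}
\label{poincare-lemma}
For large $r$,
\[
\Area(\Sigma_r)=c\cosh^2r-e^{-2r}\|\phi\|^2
\quad\text{and}\quad
H_*=\tanh r+O(e^{-4r}).
\]
\end{lem}

\begin{proof}
The metric $\sigma=e^{2r}h$ has curvature $-e^{-2r}$, and its Schwarzian derivative relative to a M\"obius flat metric is $\phi/2$. Insert these in the formulas for the fundamental forms of an Epstein surface \cite[Eqns.~3.2--3.3]{dumas2017}. The induced metric becomes $\frac14\sigma\big((1+b)\,\cdot\,,(1+b)\,\cdot\,\big)$ and the shape operator becomes $(1+b)^{-1}(1-b)$, where $b$ is self-adjoint with eigenvalues
\[
b_\pm=e^{-2r}(1\pm2|\phi|_h).
\]
The area form is therefore
\[
\tfrac14e^{2r}(1+b_+)(1+b_-)\,dA_h=\big(\cosh^2r-e^{-2r}|\phi|_h^2\big)\,dA_h .
\]
The mean curvature is $(1-b_+b_-)/(1+b_++b_-+b_+b_-)$. Since $b_++b_-=2e^{-2r}$ and $b_+b_-=O(e^{-4r})$, it differs from $\tanh r$ by $O(e^{-4r})$.
\end{proof}

Fix a region $U_0$. Integrating the area, we find a constant $v_X$ such that
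\begin{equation}
\label{poincare-volume}
\Vol(P_r;U_0)=\frac c2\,(r+\sinh r\cosh r)+v_X+\frac12e^{-2r}\|\phi\|^2 .
\end{equation}
Exchanging the two ends and replacing $U_0$ by its complement defines $v_Y$.

\subsection{Renormalized Volume}

Let $N_r$ be the compact set between the level $r$ surfaces of the two ends. The renormalized volume \cite{krasnov-schlenker2008,bbb2019} is
\[
V_R(M)=\Vol(N_r)-\frac12\int_{\partial N_r}H_*\,dA-cr .
\]
It does not depend on $r$, and it vanishes when $M$ is Fuchsian. The integral of $2H_*$ over a leaf is the derivative of its area. So Lemma \ref{poincare-lemma} and \eqref{poincare-volume} give
\begin{equation}
\label{vr-split}
V_R(M)=v_X+v_Y .
\end{equation}
We will use the following variational formula.

\begin{thm}[\cite{takhtajan-teo2003,krasnov-schlenker2008}, see also \cite{bbb2019}]
\label{vr-variation}
For fixed $Y$, the function $X\mapsto V_R(Q(X,Y))$ is smooth, and $|dV_R(\mu)|=|\mathrm{Re}\int_X\phi\mu|$. In particular its Weil--Petersson gradient has norm $\|\phi\|$.
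\end{thm}

%***********************************************
\section{Minimizing Families of Constant Mean Curvature Surfaces}
\label{minimizing-section}
%***********************************************

\subsection{Existence and Variation of Minimizers}

For $H\in[0,1)$ and a region $U$, set
\[
\E_H(U)=\Area(\partial U)-2H\Vol(U;U_0),\qquad E(H)=\inf_U\E_H(U).
\]

\begin{lem}
\label{existence-lemma}
The infimum is attained. The boundary of any minimizer is a smooth closed embedded surface, possibly disconnected, of constant mean curvature $H$.
\end{lem}

\begin{proof}
Choose $R$ so that $H_*>H$ beyond level $R$ in both ends. For any region $U$, the divergence theorem applied to $\nabla r$ gives
\[
\Area(\partial U)-\Area(\partial(U\cap P_R))\ge\int_{U\setminus P_R}2H_*\ge2H\Vol(U\setminus P_R).
\]
So intersecting with $P_R$ does not increase $\E_H$. In the same way, adding to $U$ the part of the end $Y$ beyond level $R$ does not increase area, and it does not decrease volume. Hence there is a minimizing sequence whose boundaries lie in $N_R$ and have bounded area. Compactness and lower semicontinuity for sets of finite perimeter give a minimizer among all regions.

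Any minimizer has least area among regions of its volume, so its boundary is smooth \cite{morgan2003}. The first variation shows that its mean curvature is $H$.
\end{proof}

Changing $U_0$ changes $\E_H$ by a constant. From now on we take $U_0$ to be a minimizer for $H=0$, so that $E(0)=A$. For each $H>0$ we choose a minimizer $U_H$. For $H\in[0,1)$ we write
\[
a(H)=\Area(\partial U_H),\qquad V(H)=\Vol(U_H;U_0),\qquad \alpha(H)=\frac{(1-H^2)\,a(H)}{c}.
\]
Let $B$ be the shape operator of $\partial U_H$, and let
\[
J(f)=\int_{\partial U_H}|\nabla f|^2+(2-|B|^2)f^2 .
\]
Moving $\partial U_H$ a normal distance $uf$ changes $\E_H$ by $\frac12u^2J(f)+O(u^3)$. It changes the volume by $u\int f+O(u^2)$. In particular $J\ge0$.

\begin{lem}
\label{gauss-bonnet-lemma}
We have $0\le J(1)\le2c\,(2\alpha-1)$. In particular $\alpha\ge1/2$.
\end{lem}

\begin{proof}
By the Gauss equation, the curvature of $\partial U_H$ is $K=-1+\det B\le-1+H^2<0$. So every component has negative Euler characteristic. Since $\partial U_H$ is homologous to $S$, some component projects to $S$ with nonzero degree, and its genus is at least that of $S$. Therefore $2\pi\chi(\partial U_H)\le-c$.

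The Gauss equation also gives $2-|B|^2=4(1-H^2)+2K$. By the Gauss--Bonnet theorem,
\[
J(1)=4(1-H^2)\,a+4\pi\chi(\partial U_H)\le4c\alpha-2c. \qedhere
\]
\end{proof}

\begin{lem}
\label{variation-lemma}
The functions $a$ and $V$ are nondecreasing. The function $E$ is locally Lipschitz, with $E'=-2V$ almost everywhere. At each $H\in(0,1)$ where $V$ is differentiable we have $a'=2HV'$, and
\begin{equation}
\label{lapse-bound}
J(f)\,V'(H)\ge2\Big(\int_{\partial U_H}f\Big)^2\quad\text{for every smooth } f .
\end{equation}
\end{lem}

\begin{proof}
Let $H_1<H_2$, and write $a_i=a(H_i)$ and $V_i=V(H_i)$. Using each minimizer as a competitor for the other gives
\[
2H_1(V_2-V_1)\le a_2-a_1\le2H_2(V_2-V_1)
\]
and
\[
-2(H_2-H_1)V_2\le E(H_2)-E(H_1)\le-2(H_2-H_1)V_1 .
\]
These imply every assertion except \eqref{lapse-bound}. They also show that, where $V$ is differentiable,
\[
E(H+\eta)=E(H)-2\eta V(H)-\eta^2V'(H)+o(\eta^2).
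\]
Fix $k\in\R$ and move $\partial U_H$ a normal distance $k\eta f$. Using the resulting region as a competitor for $\E_{H+\eta}$ gives
\[
E(H+\eta)\le E(H)-2\eta V(H)+\eta^2\Big(\frac{k^2}{2}J(f)-2k\int f\Big)+O(\eta^3).
\]
Hence $\frac12k^2J(f)-2k\int f+V'(H)\ge0$ for all $k$, which implies \eqref{lapse-bound}.
\end{proof}

\subsection{The Monotone Quantity}

Recall that $m=a(1-\alpha)$.

\begin{prop}
\label{monotone-prop}
The function $m$ is nonincreasing on $[0,1)$. If it is constant, then $M$ is Fuchsian.
\end{prop}

\begin{proof}
Suppose $V$ is differentiable at $H$. Lemma \ref{gauss-bonnet-lemma} and \eqref{lapse-bound} with $f=1$ give
\begin{equation}
\label{key}
c\,(2\alpha-1)V'\ge\tfrac12J(1)V'\ge a^2 .
\end{equation}
Since $m=a-(1-H^2)a^2/c$ and $a'=2HV'$, it follows that
\[
m'=\frac{2H}{c}\Big(a^2-c\,(2\alpha-1)V'\Big)\le0 .
\]
So $m'\le0$ almost everywhere.

It remains to control the singular part of the variation of $m$, which includes the jumps. For $H_1<H_2$,
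\[
m(H_2)-m(H_1)=(a_2-a_1)\Big(1-\frac{(1-H_1^2)(a_1+a_2)}{c}\Big)+\frac{(H_2^2-H_1^2)\,a_2^2}{c}.
\]
The first term is nonpositive, because $a_2\ge a_1$ and $\alpha(H_1)\ge1/2$. Thus on each compact subinterval of $[0,1)$ there is a constant $C$ for which $m(H)-CH$ is nonincreasing. The increment of a nonincreasing function is at most the integral of its derivative. Hence $m(H_2)-m(H_1)\le\int_{H_1}^{H_2}m'\le0$.

Now suppose $m$ is constant, and take $H>0$ where $V$ is differentiable. Then equality holds in \eqref{key}. So the nonnegative quadratic form $J(f)V'-2(\int f)^2$ vanishes at $f=1$. Polarizing, we get $(2-|B|^2)V'=2a$ at every point, so $|B|$ is constant.

The traceless part of the second fundamental form is the real part of a holomorphic quadratic differential. It has a zero on each component, since each has genus at least two. Its norm is constant, so it vanishes. Thus every component of $\partial U_H$ lifts to surfaces equidistant from planes. A component of nonzero degree over $S$ carries a subgroup of finite index in $\Gamma$. This subgroup preserves a round circle, so $M$ is Fuchsian.
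\end{proof}

\subsection{Behavior at Infinity}

We first show that the minimizers eventually enclose any given leaf of the Poincar\'e family.

\begin{lem}
\label{exhaustion-lemma}
For each large $r$, we have $P_r\subset U_H$ for all $H$ close enough to $1$.
\end{lem}

\begin{proof}
Let $D$ be a round disk with closure in $\Omega_-$. Let $\rho$ be the signed distance in $\H^3$ from the plane bounded by $\partial D$, negative on the side of $D$. Let $W$ be the preimage in $\H^3$ of the closure of $M\setminus U_H$. The set $W$ does not accumulate at any point of $\Omega_-$, so $\rho\to+\infty$ at infinity in $W$. Hence $\rho$ attains a minimum $\rho_0$ on $W$, necessarily on $\partial W$.

At the minimum, the set $\{\rho\le\rho_0\}$ touches the boundary of the preimage of $U_H$ from the inside. Comparing mean curvatures gives $\tanh\rho_0\ge H$. So the preimage of $U_H$ contains $\{\rho<\artanh H\}$.

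Letting $D$ vary, we see that $U_H$ contains the component of the complement of the convex core that faces $Y$. Fixing $D$, we see that $U_H$ contains any given compact set once $H$ is close to $1$. The set $P_r$ lies in the union of that component and a compact set.
\end{proof}

\begin{prop}
\label{expansion-prop}
As $H\to1$,
\[
E(H)=c\,(1-H\artanh H)-2Hv_X-(1-H)\|\phi\|^2+O\big((1-H)^2\big).
\]
\end{prop}

\begin{proof}
Put $t=\artanh H$, so that $(1+H)e^{-2t}=1-H$. By Lemma \ref{poincare-lemma} and \eqref{poincare-volume},
\[
\E_H(P_t)=c\,(1-Ht)-2Hv_X-(1-H)\|\phi\|^2 .
\]
Since $E(H)\le\E_H(P_t)$, it is enough to show that $\E_H(U_H)\ge\E_H(P_t)-O(e^{-4t})$.

Choose $C$ with $|H_*-\tanh r|\le Ce^{-4r}$ for large $r$, and fix a large $r_0$ with $Ce^{2-2r_0}<1$. For $H$ near $1$, both $U_H$ and $P_t$ contain $P_{r_0+1}$, by Lemma \ref{exhaustion-lemma}. The flux of $\nabla r$ through $\partial U_H$ is at most $a(H)$, and its flux through $\Sigma_t$ is $\Area(\Sigma_t)$. So the divergence theorem gives
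\[
\E_H(U_H)-\E_H(P_t)\ge2\int_{U_H\setminus P_t}(H_*-H)+2\int_{P_t\setminus U_H}(H-H_*).
\]
Consider a point where one of the integrands is negative. There $H$ lies between $\tanh r$ and $H_*$, so both $|H_*-H|$ and $|\tanh r-\tanh t|$ are at most $Ce^{-4r}$. On the other hand,
\[
|\tanh r-\tanh t|\ge e^{-2r-2}\min(1,|r-t|).
\]
By the choice of $r_0$ we conclude first that $|r-t|<1$, and then that $|r-t|=O(e^{-2t})$. The leaves near level $t$ have area $O(e^{2t})$, so the set of such points has volume $O(1)$. The integrands are $O(e^{-4t})$ on this set, and the estimate follows.
\end{proof}

The term $v_X$ in this expansion corresponds to the isoperimetric description of $V_R$ in \cite{vpv2021}. We need the next term as well. To extract it, consider the area deficit relative to the Fuchsian case,
\[
\delta(H)=\frac{c}{1-H^2}-a(H)=\frac{c\,(1-\alpha)}{1-H^2}.
\]
Note that $m=\alpha\delta$. By Lemma \ref{variation-lemma}, we have $(E/H)'=-a/H^2$ almost everywhere. So the locally Lipschitz function $\big(c(1-H\artanh H)-E(H)\big)/H$ has derivative $-\delta/H^2$. By Proposition \ref{expansion-prop} it tends to $2v_X$ as $H\to1$. Hence for $0<\epsilon<1$,
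\begin{equation}
\label{deficit-identity}
\int_\epsilon^1\frac{\delta(H)}{H^2}\,dH=\frac{c\,(1-\epsilon\artanh\epsilon)-E(\epsilon)}{\epsilon}-2v_X ,
\end{equation}
where the integral is understood as an improper one.

We can now prove Theorem \ref{main-intro}, in a slightly more precise form.

\begin{thm}
\label{main-result}
We have $m(H)\to\|\phi\|^2$ as $H\to1$. Consequently $c/2\le A\le c$ and $\|\phi\|^2\le A(1-A/c)$, with equality exactly when $M$ is Fuchsian.
\end{thm}

\begin{proof}
By \eqref{deficit-identity} and Proposition \ref{expansion-prop},
\begin{equation}
\label{average}
\frac{1}{1-\epsilon}\int_\epsilon^1\frac{\delta(H)}{H^2}\,dH\to\|\phi\|^2\quad\text{as }\epsilon\to1 .
\end{equation}
By Proposition \ref{monotone-prop}, $m$ has a limit $m_1\in[-\infty,m(0)]$.

Suppose that $m_1=-\infty$, and let $H$ be near $1$. If $\alpha\le2$ then $\delta=m/\alpha\le m/2$. If $\alpha>2$ then $\delta\le-c/(1-H^2)$. So $\delta\to-\infty$, which contradicts \eqref{average}.

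Thus $m_1$ is finite, and $\alpha(1-\alpha)=(1-H^2)m/c$ tends to $0$. Since $\alpha\ge1/2$, it follows that $\alpha\to1$ and $\delta\to m_1$. Now \eqref{average} gives $m_1=\|\phi\|^2$.

Therefore $0\le\|\phi\|^2\le m(0)=A(1-A/c)$, and in particular $A\le c$. The bound $A\ge c/2$ is Lemma \ref{gauss-bonnet-lemma} at $H=0$.

If $\|\phi\|^2=m(0)$, then $m$ is constant and $M$ is Fuchsian. Conversely, if $M$ is Fuchsian then $\phi=0$. In that case $A=c$, because the projection to the totally geodesic surface does not increase area.
\end{proof}

For $H$ near $1$, Lemma \ref{exhaustion-lemma} and the maximum principle identify $\partial U_H$ with a leaf of the foliation studied in \cite{mazzeo-pacard2011,quinn2020}. The proof above does not depend on this fact.

%***********************************************
\section{Renormalized Volume in Quasi-Fuchsian Manifolds}
\label{volume-section}
%***********************************************

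\subsection{Renormalized Volume and Least Area}

Put $\beta=2A/c-1$, which lies in $[0,1]$. Then $m(0)=\frac c4(1-\beta^2)$, and Theorem \ref{main-intro} reads
\begin{equation}
\label{beta-form}
\|\phi\|^2\le\frac c4\,(1-\beta^2).
\end{equation}

\begin{prop}
\label{area-volume-prop}
We have $\beta>0$ and $V_R(M)\ge-\frac c2\log\beta$.
\end{prop}

\begin{proof}
By Proposition \ref{monotone-prop},
\[
(2\alpha-1)^2=1-\frac{4(1-H^2)\,m}{c}\ge1-(1-H^2)(1-\beta^2).
\]
Let $R(H)=\sqrt{\beta^2+(1-\beta^2)H^2}$ be the square root of the right side. Since $\alpha\ge1/2$ we get $2\alpha-1\ge R$, and so
\[
\frac{\delta(H)}{H^2}\le\frac c2\cdot\frac{1-R}{H^2(1-H^2)}=\frac c2\,G'(H),
\qquad\text{where}\quad
G(H)=\frac{R-1}{H}+\log\frac{1+H}{R+H}.
\]
The formula for $G'$ follows by differentiating and using $1-R^2=(1-\beta^2)(1-H^2)$. Note that $G(1)=0$.

Using $U_0$ as a competitor gives $E(\epsilon)\le A=\frac c2(1+\beta)$. Hence \eqref{deficit-identity} implies
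\begin{align*}
2v_X&\ge\frac{c\,(1-\beta)}{2\epsilon}-c\artanh\epsilon+\frac c2\,G(\epsilon)\\
&=\frac c2\Big(\frac{R(\epsilon)-\beta}{\epsilon}+\log\frac{1+\epsilon}{R(\epsilon)+\epsilon}\Big)-c\artanh\epsilon .
\end{align*}
We have $R(\epsilon)\ge\beta$, and $R(\epsilon)\to\beta$ as $\epsilon\to0$. Since $v_X$ is finite, letting $\epsilon\to0$ shows that $\beta>0$ and $v_X\ge-\frac c4\log\beta$.

The complement of $U_0$ is a least area region when the ends are exchanged, so the same bound holds for $v_Y$. Now apply \eqref{vr-split}.
\end{proof}

\subsection{Renormalized Volume and Weil--Petersson Distance}

Combining \eqref{beta-form} with Proposition \ref{area-volume-prop} bounds the gradient of $V_R$ by a function of $V_R$ itself.

\begin{cor}
\label{gradient-cor}
Every quasi-Fuchsian manifold satisfies $\|\phi\|^2\le\frac c4\big(1-e^{-4V_R/c}\big)$. \qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{volume-intro}]
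The second inequality is Proposition \ref{area-volume-prop}. For the first, let $X_s$ be a path from $Y$ to $X$ with unit Weil--Petersson speed, and put $u(s)=V_R(Q(X_s,Y))$. Then $u(0)=0$ and $u\ge0$. By Theorem \ref{vr-variation} and Corollary \ref{gradient-cor},
\[
|u'|\le\frac{\sqrt c}{2}\sqrt{1-e^{-4u/c}} .
\]
So for each $\epsilon>0$, the smooth function $\arcosh\big(e^{2(u+\epsilon)/c}\big)$ has derivative at most $1/\sqrt c$. Integrate along the path, let $\epsilon\to0$, and minimize over paths. The result is
\begin{equation}
\label{log-cosh}
V_R(Q(X,Y))\le\frac c2\log\cosh\Big(\frac{d_\WP(X,Y)}{\sqrt c}\Big). \qedhere
\end{equation}
\end{proof}

The chain \eqref{chain} follows from $A\le c$, from $1-\beta\le-\log\beta$ and from $\log\cosh x\le x^2/2$. Its sharpness as $Y\to X$ follows from \eqref{ahlfors-weill}.

%***********************************************
\section{Bers Slices and Mapping Tori}
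\label{applications-section}
%***********************************************

\subsection{Filling in Punctures}

We will reduce the punctured case of each theorem to the closed case. Let $X$ be a punctured hyperbolic surface of finite area. For large $n$, let $X_n$ be the closed hyperbolic orbifold obtained by placing a cone point of order $n$ at each puncture, and let $h_n$ be its metric.

By the Schwarz lemma, the $h_n$ increase with $n$ and satisfy $h_n\le h$. Their limit is a hyperbolic metric bounded by $h$. By the Gauss--Bonnet theorem it has the same area as $h$, so it equals $h$. The convergence is smooth on compact subsets of $X$ by elliptic regularity. Consequently the uniformizing maps of $X_n$, normalized at a base point, converge locally uniformly to the uniformizing map of $X$.

\subsection{The Radius of a Bers Slice}

\begin{proof}[Proof of Theorem \ref{bers-intro}]
For a closed surface, the upper bound is \eqref{beta-form}. The mean of $|\phi|_h^2$ is unchanged by finite covers. By Selberg's lemma, the bound therefore holds for closed orbifolds, and it remains to treat punctured surfaces.

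A point $\phi$ in the Bers slice of a punctured surface $X$ comes from a smooth Beltrami differential $\mu$ on the conjugate surface that vanishes near the punctures. The same $\mu$ defines a point $\phi_n$ in the Bers slice of $X_n$. The lifts of $\mu$ by the uniformizing maps converge pointwise, and they share a bound less than $1$. So the normalized solutions of the Beltrami equation converge, and $\phi_n\to\phi$ locally uniformly on $X$. By Fatou's lemma,
\[
\|\phi\|^2\le\liminf\tfrac14\Area(X_n)=\tfrac14\Area(X).
\]
The bound passes to the closure of the slice by continuity.

We turn to the lower bound. Let $X$ be closed and let $q\ne0$ be a holomorphic quadratic differential. The Beltrami differentials $\zeta\bar q/|q|$, for $|\zeta|<1$, define a holomorphic disk in the Bers slice through $0$. By \eqref{ahlfors-weill}, its derivative at $0$ has norm at least $\|q\|_1/2\|q\|$. Cauchy's estimate then gives
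\begin{equation}
\label{cauchy}
\sup_Y\|\phi(X,Y)\|\ge\frac{\|q\|_1}{2\|q\|}.
\end{equation}

We choose $q$ at random. Let $q_1,\dots,q_N$ be an orthonormal basis of the holomorphic quadratic differentials, where $N=3c/4\pi$. Put $k=\sum|q_j|_h^2$, so that $\int k=N$ and $k(x)=\sup|q(x)|_h^2/\|q\|^2$. The ball of radius $r$ about any point $x$ is embedded. In the disk model centered at $x$, the mean value inequality gives
\[
\|q\|^2\ge|q(0)|^2\int_{|z|<\tanh(r/2)}\frac{(1-|z|^2)^2}{4}\,dx\,dy=\frac{4\pi}{3}\big(1-\sech^6(r/2)\big)\,|q(x)|_h^2 .
\]
So $k\le k_r$, where $1/k_r=\frac{4\pi}{3}\big(1-\sech^6(r/2)\big)$.

Let $q=\sum\xi_jq_j$, with independent standard complex Gaussian coefficients. Then
\[
\mathbb E\|q\|_1=\frac{\sqrt\pi}{2}\int\sqrt k\ \ge\ \frac{\sqrt\pi}{2}\,\frac{N}{\sqrt{k_r}}
\qquad\text{and}\qquad
\mathbb E\|q\|\le\sqrt N .
\]
Hence some $q\neq0$ satisfies
\[
\frac{\|q\|_1^2}{\|q\|^2}\ge\frac{\pi N}{4k_r}=\frac\pi4\big(1-\sech^6(r/2)\big)\,c .
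\]
Inserting this in \eqref{cauchy} completes the proof.
\end{proof}

The upper bound extends beyond quasi-Fuchsian manifolds.

\begin{cor}
Let $M$ be a convex co-compact hyperbolic $3$-manifold with incompressible boundary, and let $\phi$ be the quadratic differential at infinity on $\partial M$. Then
\[
\|\phi\|^2\le\frac\pi2|\chi(\partial M)|\quad\text{and}\quad\|\phi\|_1\le\pi|\chi(\partial M)| .
\]
\end{cor}

\begin{proof}
The cover of $M$ associated to a boundary component is quasi-Fuchsian, and it has the same projective structure on that component. Apply Theorem \ref{bers-intro} to each component, and then the Cauchy--Schwarz inequality.
\end{proof}

The quantity $\|\phi\|_1$ is the extremal length of the measured foliation at infinity introduced in \cite{schlenker2017}.

\subsection{Volumes of Mapping Tori}

\begin{proof}[Proof of Theorem \ref{torus-intro}]
The second inequality is \eqref{linch}. For the first, suppose that $S$ is closed, and fix a point $X$ of its Teichm\"uller space. By \cite{kojima-mcshane2018,brock-bromberg2016}, the volume of the convex core of $Q(\psi^{-n}X,\psi^nX)$ is $2n\Vol(M_\psi)+O(1)$. By \cite{schlenker2013}, the renormalized volume differs from the volume of the convex core by a bounded amount. Since $\log\cosh x\le x$, inequality \eqref{log-cosh} gives
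\[
2n\Vol(M_\psi)+O(1)\le\frac{\sqrt c}{2}\,d_\WP(\psi^{-n}X,\psi^nX)\le\frac{\sqrt c}{2}\cdot2n\,d_\WP(X,\psi X).
\]
Divide by $2n$, let $n\to\infty$, and take the infimum over $X$. Since $\sqrt c/2=\sqrt{\pi|\chi(S)|/2}$, this is the claim.

Now suppose that $S$ has punctures. For large $n$, let $S_n$ be the orbifold with cone points of order $n$ at the punctures. The mapping torus $M_n$ of $\psi$ on $S_n$ is an orbifold Dehn filling of $M_\psi$. By Thurston's Dehn filling theorem \cite{thurston1979}, $\Vol(M_n)\to\Vol(M_\psi)$.

Choose a characteristic cover of $S_n$ by a closed surface $\hat S$, of degree $d$ say. Then $\psi$ lifts to a pseudo-Anosov map $\hat\psi$ of $\hat S$, whose mapping torus has volume $d\Vol(M_n)$. Also $|\chi(\hat S)|\le d\,|\chi(S)|$.

Lifting conformal structures maps the Teichm\"uller space of $S$ to that of $\hat S$, and this map intertwines $\psi$ and $\hat\psi$. Because $h_n\le h$, lifting multiplies the $L^2$ norm of a Beltrami differential by at most $\sqrt d$. So $\|\hat\psi\|_\WP\le\sqrt d\,\|\psi\|_\WP$. The closed case, applied to $\hat\psi$, now gives
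\[
\Vol(M_n)\le\sqrt{\tfrac\pi2|\chi(S)|}\;\|\psi\|_\WP .
\]
Letting $n\to\infty$ finishes the proof.
\end{proof}

For the monodromy of the figure-eight knot complement we have $|\chi(S)|=1$, $\Vol(M_\psi)=2.0298\ldots$ and $\log\lambda=0.9624\ldots$. The ratio of volume to $\log\lambda$ is $2.109\ldots$. So the constant $\pi$ in Theorem \ref{torus-intro} is within a factor of $3/2$ of the best possible one.

\end{document}
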